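\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Conj}[Thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Example}[Thm]{Example}
\newtheorem{Question}[Thm]{Question}
\numberwithin{equation}{section}

\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\mbA}{\mathbb{A}}
\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\mfj}{\mathfrak{j}}
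\newcommand{\msp}{\mathsf{p}}
\newcommand{\ratmap}{\dashrightarrow}

\title[Birational rigidity of hypersurface fibrations]{On birational rigidity of fibrations in Fano hypersurfaces of index 1}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an effective analogue of Sarkisov's theorem for fibrations in hypersurfaces of degree $N \ge 4$ in $\mbP^N$: if the total space is nonsingular and the discriminant exceeds an explicit bound, then the fibration is birationally superrigid.
The fibers and the dimension of the base are unrestricted, and the bound is asymptotically optimal.
We also disprove Pukhlikov's conjecture that the $K$-condition suffices, by constructing rational Fano--Mori fiber spaces which satisfy it and have birationally superrigid general fiber.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

We work over $\mbC$.
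Sarkisov \cite{Sar} proved that a standard conic bundle over $B$ with discriminant $\Delta$ has no other conic bundle structure if $4 K_B + \Delta$ is effective.
Pukhlikov obtained similar results for fibrations in hypersurfaces of degree $N$ in $\mbP^N$, first over $\mbP^1$ \cite{Puk00} and then, for $N \ge 10$, over higher dimensional bases \cite{Puk15,Puk22} (see also \cite{Puk23}).
He requires every fiber to satisfy conditions of general position.
For this reason his results apply to general fibrations over a base of dimension at most $\frac{1}{2}(N-7)(N-6) - 6$.

In \cite{Puk22}, a {\it Fano--Mori fiber space} is a Mori fiber space $\pi \colon X \to B$ such that $X$ is factorial, $B$ is nonsingular, rationally connected and of positive dimension, and all fibers are irreducible, reduced and of dimension $\dim X - \dim B \ge 3$.
It satisfies the $K$-{\it condition} if a divisor $Q$ on $B$ is pseudo-effective whenever $|-n K_X + \pi^* Q| \ne \emptyset$ for some $n \ge 1$.
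Pukhlikov proposed that this condition makes further assumptions on the special fibers unnecessary.

\begin{Conj}[{\cite[Conjecture 0.1]{Puk22}}] \label{conj}
A Fano--Mori fiber space which satisfies the $K$-condition and has birationally (super)rigid general fiber is birationally (super)rigid, and every birational map from it to a rationally connected fiber space is fiberwise.
\end{Conj}

This paper has two aims.
We remove all assumptions on the fibers and on the dimension of the base when the total space is nonsingular and sufficiently twisted, and we show that Conjecture \ref{conj} is false.

\begin{Def}
Let $N \ge 4$ and let $B$ be a nonsingular projective variety of positive dimension.
A {\it hypersurface fibration of degree $N$} is a morphism $\pi \colon X \to B$, where $X$ is a divisor in the projectivization of a vector bundle of rank $N+1$ on $B$, all of whose fibers are hypersurfaces of degree $N$ in $\mbP^N$.
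The fibers may be reducible or non-reduced.
We call $X/B$ {\it nonsingular} if $X$ is.
We set
\[
\mcU := \pi_* \mcO_X (-K_{X/B}), \qquad \Lambda := - \frac{1}{N+1} c_1 (\mcU),
\]
and
\[
c_4 := 74, \qquad c_5 = c_6 = c_7 := 8, \qquad c_N := 2 + \frac{6}{N-7} \quad (N \ge 8).
\]
\end{Def}

\begin{Rem}
By adjunction, $\mcU$ is a twist of the bundle of linear forms on the fibers, and $X$ is defined by a section of $\operatorname{Sym}^N \mcU \otimes \det \mcU^{-1}$.
Hence the discriminant divisor of $X/B$ has class $(N+1)(N-1)^N \Lambda$.
\end{Rem}

The following is our main theorem.

\begin{Thm} \label{mainthm}
Let $\pi \colon X \to B$ be a nonsingular hypersurface fibration of degree $N \ge 4$.
If $c_N K_B + \Lambda$ is pseudo-effective, then $X/B$ is birationally superrigid, and every dominant rational map from $X$ with irreducible uniruled general fiber factors through $\pi$.
In particular $X$ is not ruled.
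\end{Thm}

We have $c_N \to 2$, and the theorem fails for any constant smaller than $2N/(N+1)$ (Example \ref{ex:sharp}).
For a hypersurface of bi-degree $(m,N)$ in $\mbP^k \times \mbP^N$, the hypothesis reads $m \ge c_N (k+1)$, with $k$ arbitrary.
For the general fibrations treated in \cite{Puk15}, the weaker bound $m \ge \frac{N}{N-1}(k+1)$ is known to suffice, so Theorem \ref{mainthm} does not contain that result.

The next theorem disproves Conjecture \ref{conj} in every fiber dimension at least $3$.
It also shows that ``nonsingular'' cannot be weakened to ``factorial and terminal'' in Theorem \ref{mainthm}, whatever the constant.

\begin{Thm} \label{mainthm2}
For every $N \ge 4$ and every $j \ge 0$, there is a hypersurface fibration $X/\mbP^1$ of degree $N$, with fiber class $F$, which has the following properties:
\begin{enumerate}
\item $X/\mbP^1$ is a Fano--Mori fiber space whose general fiber is nonsingular, hence birationally superrigid.
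\item $-K_X + j F$ is not pseudo-effective, and $\deg \Lambda > j$. In particular the $K$-condition holds.
\item $X$ is rational.
\end{enumerate}
\end{Thm}

The $K$-condition is often imposed only on movable linear systems.
We call this weaker requirement the {\it movable $K$-condition}.
The expectation that it implies rigidity goes back to Grinenko (see \cite[\S 0.6]{Puk04}), and a singular del Pezzo fibration for which it does not was given in \cite{Ahm}.
In higher dimensions it is insufficient even for nonsingular total spaces.

\begin{Thm} \label{mainthm3}
For every $N \ge 4$, there is a nonsingular hypersurface fibration $\pi \colon X \to \mbP^{N-3}$ of degree $N$ which is a Fano--Mori fiber space, satisfies the movable $K$-condition, and admits a pencil of rationally connected varieties not factoring through $\pi$.
\end{Thm}

The examples in Theorem \ref{mainthm2} are singular, and those in Theorem \ref{mainthm3} have big anticanonical class.
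Thus the following is left open.

\begin{Question}
Does Conjecture \ref{conj} hold when $X$ is nonsingular?
\end{Question}

The proof of Theorem \ref{mainthm} does not exclude maximal singularities in special fibers.
As in \cite{Puk15}, we modify the base and restrict the fibration to a moving curve.
We then show that the maximal singularities, taken together, would violate semipositivity for a sheaf of linear forms.
The only local input is a bound for the average order of vanishing of a basis of linear forms.
Averages of this kind are combined with semipositivity by Codogni and Patakfalvi \cite{CP} in their work on the CM line bundle.

\section{Preliminaries}

For a prime divisor $E$ over a variety, we write $v_E$ for its valuation and $a (E)$ for its discrepancy.
Pullbacks of divisors on $B$ are often denoted by the same letter.
We use standard facts on singularities of pairs and multiplier ideals from \cite{KM,Laz}.

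\subsection{Birational superrigidity}

\begin{Def}
A {\it Mori fiber space} is an extremal $K_X$-negative contraction $X \to B$ with $\dim B < \dim X$, where $X$ is projective, $\mbQ$-factorial and terminal.
It is {\it birationally superrigid} if every birational map $X \ratmap X'$ to a Mori fiber space $X'/S$ induces a birational map $B \ratmap S$ and an isomorphism of the generic fibers.
\end{Def}

Superrigidity of the nonsingular fibers is used in the following form.

\begin{Thm}[\cite{IM,dFEM03,dF}] \label{thm:dF}
Let $V \subset \mbP^N$ be a nonsingular hypersurface of degree $N \ge 4$ and $\mcH \subset |-n K_V|$ a movable linear system.
Then $(V, \frac{1}{n} \mcH)$ is canonical.
\end{Thm}

\begin{Rem} \label{rem:fibers}
Let $X/B$ be a nonsingular hypersurface fibration.
Its restriction to a general complete intersection curve in $B$ is nonsingular.
If $f_0 + s f_1 + \cdots = 0$ is a local equation of this restriction, where $s$ is a parameter on the curve, then the singular locus of $(f_0 = 0)$ misses $(f_1 = 0)$ and is therefore finite.
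Hence the closed set $Z_B \subset B$ over which the fibers are not integral has codimension at least $2$.
By the Lefschetz theorem, $\Pic (X) = \mbZ K_X \oplus \pi^* \Pic (B)$, so $X/B$ is a Mori fiber space.
\end{Rem}

\subsection{Reduction to curves}

A $\mbQ$-divisor $D$ on a nonsingular projective variety $W$ is {\it nonnegative on general curves} if there are a dense open set $W^{\circ}$ and a closed set $\Sigma$ of codimension at least $2$ such that $(D \cdot \Gamma) \ge 0$ for every irreducible curve $\Gamma$ which meets $W^{\circ}$ and misses $\Sigma$.
A {\it resolution} of a movable linear system $\mcH$ on $X$ is a birational morphism $W \to X$ from a nonsingular projective variety on which the birational transform $\mcH_W$ is free.
The following is a form of the Noether--Fano method.

\begin{Prop} \label{prop:NF}
Let $X/B$ be a nonsingular hypersurface fibration and $P$ a pseudo-effective $\mbQ$-divisor on $B$.
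Suppose that $K_W + \frac{1}{n} \mcH_W - P$ is nonnegative on general curves for every movable $\mcH \subset |-n K_X + \pi^* Q|$ with $n > 0$ and every resolution $W$ of $\mcH$.
Then the conclusions of Theorem \ref{mainthm} hold.
\end{Prop}

\begin{proof}
The curves used below move in covering families, so $P$ is nonnegative on them.

Let $\varphi \colon X \ratmap T$ have irreducible uniruled general fiber, with $\dim T > 0$, and let $\mcH$ be the transform of a very ample linear system on $T$.
A general free rational curve $\Gamma$ in a general fiber of $W \to T$ misses $\Sigma$ by \cite[II.3.7]{Kol96}.
Since $(K_W \cdot \Gamma) < 0$ and $(\mcH_W \cdot \Gamma) = 0$, we must have $n = 0$.
Thus $\varphi$ factors through $\pi$.

Let $X \ratmap X'$ be a birational map to a Mori fiber space $X'/S$.
Take a very ample system $\mcH' = |-n' K_{X'} + A'|$, where $A'$ is the pullback of a very ample divisor on $S$.
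Let $\mcH$ be its transform on $X$ and $W$ a resolution of $\mcH$.
Note that $n > 0$ and that $W$ dominates $X'$.
A general complete intersection curve in a general fiber of $X'/S$ misses the image of $\Sigma$ and the locus over which $W \to X'$ is not an isomorphism.
Applying the hypothesis to this curve gives $n' \ge n$.
Since $X'$ is terminal,
\[
K_W + \tfrac{1}{n'} \mcH_W \sim_{\mbQ} \tfrac{1}{n'} A' + E',
\]
where $E'$ is effective and contains every exceptional divisor of $W \to X'$.
Restrict this relation to a general fiber $W_b$ of $W \to B$ and push it forward to $X_b$.
The left side becomes $(1 - n/n') K_{X_b}$ and the right side is effective.
Hence $n = n'$, the free divisor $A'|_{W_b}$ is trivial, and $E'|_{W_b}$ is exceptional over $X_b$.
In particular $W \to S$ factors rationally through $B$.

Let $G$ be the pullback to $W$ of a general very ample divisor on $B$.
If its image on $X'$ met a general fiber of $X'/S$, that image would be ample over $S$.
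Then $G + l A' + l E'$ would be big for $l \gg 0$.
This is impossible, since its restriction to $W_b$ is equivalent to an exceptional divisor.
Therefore $B \ratmap S$ is birational.
The induced map of generic fibers contracts no divisor, because $E'|_{W_b}$ is exceptional over $X_b$.
Both generic fibers are Fano varieties with class group of rank $1$.
So the map is an isomorphism in codimension $1$, and hence an isomorphism.
\end{proof}

\subsection{A semipositivity lemma}

Let $g \colon Y \to C$ be a fibration from a nonsingular projective variety onto a nonsingular curve, with fiber class $F$.
Let $\Delta$ be a $\mbQ$-divisor on $Y$ with simple normal crossing support and coefficients in $[0,1)$.
If $L$ is an integral divisor with $L \sim_{\mbQ} K_{Y/C} + \Delta$, then $g_* \mcO_Y (L)$ is nef.
This is Fujita's theorem \cite{Fuj} applied to a cyclic cover (see \cite[Chapter 2]{Vie}).
Note that a semiample $\mbQ$-divisor can always be absorbed in $\Delta$.
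We need the following variant, which is proved by an argument of Viehweg.

\begin{Lem} \label{lem:semipos}
Let $q \ge 1$ be a rational number and $L$ an integral divisor with $L \sim_{\mbQ} q (K_{Y/C} + \Delta)$.
If $\mcW = g_* \mcO_Y (L)$ is non-zero, then its slope satisfies $\mu (\mcW) \ge -q$.
\end{Lem}

\begin{proof}
For a log resolution $\sigma \colon Y' \to Y$, write $K_{Y'} + \Delta' = \sigma^* (K_Y + \Delta) + Z$, where $\Delta', Z \ge 0$ have no common component.
Replacing $L$ by $\sigma^* L + \lceil q Z \rceil$ and $\Delta$ by $\Delta' + \frac{1}{q} (\lceil q Z \rceil - q Z)$ preserves $\mcW$ and the hypotheses.
So we may assume that the image of $g^* \mcW \to \mcO_Y (L)$ is $\mcO_Y (L - D)$, where $D + \Delta$ has simple normal crossing support.

Let $\mu_0$ be the minimal slope of a quotient of $\mcW$ and let $\beta > - \mu_0$ be rational.
The $\mbQ$-twist of $\mcW$ by a divisor of degree $\beta$ is ample, so $L - D + \beta F$ is semiample.
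Put $\kappa = 1 - 1/q$, $m = \lceil \kappa \beta \rceil$ and $D_0 = \lfloor \Delta + \kappa D \rfloor$.
Then $0 \le D_0 \le D$, so $g_* \mcO_Y (L - D_0) = \mcW$.
Moreover
\[
L - D_0 + m F \sim_{\mbQ} K_{Y/C} + \{ \Delta + \kappa D \} + \kappa (L - D + \beta F) + (m - \kappa \beta) F.
\]
Fujita's theorem gives $- \mu_0 \le m \le \kappa \beta + 1$.
Letting $\beta \to - \mu_0$, we obtain $\mu_0 \ge -q$.
\end{proof}

\subsection{Log canonical thresholds on nonsingular fibers}

We use the following results.
\begin{enumerate}
\item[(A)] An ideal $I$ of finite colength at a nonsingular point of an $m$-fold has multiplicity $e (I) \ge (m/\lct (I))^m$ \cite{dFEM04}.
\item[(B)] Let $V$ be a nonsingular hypersurface of dimension at least $4$ with hyperplane class $H$, and let $Z \equiv H^2$ be an effective $\mbQ$-cycle. Then the locus where $\mult Z > 1$ has dimension at most $1$. This is due to Pukhlikov; see \cite[\S 4]{dFEM03} and \cite[Proposition 2.1]{Suz}.
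\item[(C)] Let $h \colon V \to T$ be a smooth proper morphism of relative dimension $1$ between nonsingular varieties, and let $Z \subset V$ be a local complete intersection of codimension $2$ which is finite over $T$. Then $\lct (T, h_* [Z]) \le \frac{1}{4} \lct (V, Z)^2$ \cite[Theorem 1.1]{dFEM03}.
\item[(D)] An effective $\mbQ$-divisor of degree $d \ge 2$ on a projective space with coefficients at most $1$ has log canonical threshold at least $2/d$ \cite[\S 3]{dFEM03}.
\end{enumerate}

\begin{Prop} \label{prop:lct}
Let $V$ and $\mcH$ be as in Theorem \ref{thm:dF} and put $M = \frac{1}{n} \mcH$.
Then $\lct (V, M) \ge c_N/(c_N - 1)$.
\end{Prop}

\begin{proof}
We may assume that $\mcH$ is a pencil, spanned by $D_1$ and $D_2$.
Put $Z = \frac{1}{n^2} D_1 \cdot D_2$ and fix a point $\msp \in V$.
We bound the threshold at $\msp$.

{\it Case $N \ge 7$.}
Following Zhuang \cite{Zhu}, we apply Nadel vanishing to $2M$.
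By (A) on a general surface section and inversion of adjunction, $(V, 2M)$ is log canonical wherever $\mult Z \le 1$.
Let $Y$ be a general hyperplane section through $\msp$.
It is nonsingular of dimension $m = N-2$ with $K_Y \sim 0$, and by (B) the pair $(Y, 2 M|_Y)$ is log canonical outside a finite set.
By inversion of adjunction it suffices to bound $\gamma = \lct_{\msp} (Y, M|_Y)$.
We may assume that $\gamma < 2$.
Then $\gamma$ is computed by a divisor $E$ with center $\msp$.

For a rational number $\gamma' \in (\gamma, 2)$, let $J$ be the multiplier ideal of $\gamma' M|_Y$.
It defines a finite scheme, and $H^1 (Y, J (2)) = 0$.
So this scheme imposes independent conditions on quadrics.
Its ideal sheaf $I$ in $\mbP^{m+1}$ is therefore $3$-regular, hence generated by cubics.
At $\msp$ we get $e (J) = e (I) \le 3^{m+1}$ by B\'ezout's theorem, and (A) gives $\lct_{\msp} (J) \ge \lambda := m \cdot 3^{-1-1/m}$.
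On the other hand, $v_E (J) > (\gamma'/\gamma - 1)(a (E) + 1)$ by the definition of $J$.
Letting $\gamma' \to 2$, we obtain $\gamma \ge 2 \lambda/(\lambda + 1)$.
The assertion follows, since $\lambda > 4/3$ for $N = 7$ and $\lambda \ge (N-4)/3$ for $N \ge 8$.

{\it Case $N = 5, 6$.}
We use the projection method of \cite[\S 4]{dFEM03}.
Projection from a general line maps $Z$ birationally onto a $\mbQ$-divisor $\bar{Z}$ of degree $N$ on $\mbP^{N-2}$, whose coefficients are at most $1$ by (B).
No other point of $Z$ has the same image as $\msp$.
The projection factors through a map $V \to \mbP^{N-1}$ which is \'etale at $\msp$.
Thus, over a neighborhood of the image of $\msp$, we can apply (C) to the $\mbP^1$-bundle resolving $\mbP^{N-1} \ratmap \mbP^{N-2}$.
Together with (D), this gives $\lct_{\msp} (V, M)^2 \ge 4 \lct (\bar{Z}) \ge 8/N > (8/7)^2$.

{\it Case $N = 4$.}
The threshold at $\msp$ is the infimum of $(a (E) + 1)/v_E (M)$ over the divisors $E$ with center $\msp$.
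For such an $E$, put $\varepsilon = a (E) + 1 - v_E (M)$.
We must show that $a (E) + 1 \le 74 \varepsilon$.

Blow up the successive centers of $E$.
Let $\delta_i + 1$ be the codimension of the $i$th center and let $\nu_1 \ge \nu_2 \ge \cdots$ be the multiplicities of the transforms of $M$ along the centers.
The technique of counting multiplicities \cite[Chapter 2]{Puk13} gives positive integers $p_i$, with $p_1 = v_E (\mathfrak{m}_{\msp})$, such that
\[
a (E) = \sum p_i \delta_i, \qquad v_E (M) = \sum p_i \nu_i, \qquad \sum p_i \nu_i^2 \le \mult_{\msp} Z \cdot \sum_{\delta_i = 2} p_i.
\]
Since $\mult_{\msp} Z \le 4$, it follows that
\begin{equation} \label{eq:count}
\sum p_i (2 - \nu_i)^2 \le 4 (\varepsilon - 1).
\end{equation}

If there is a second center, we claim that $\nu_2 \le 5/3$.
A point of that center determines a line $\ell$ through $\msp$.
A general hyperplane containing $\ell$ cuts out a nonsingular K3 surface $S$.
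Write $M|_S = b \ell + M'$ with $M'$ movable, where $b = 0$ if $\ell \not\subset V$.
The multiplicities of $M'$ at $\msp$ and at the chosen infinitely near point have sum at least $\nu_1 + \nu_2 - 2b$.
The sum of their squares is at most $({M'}^2) = 4 - 2b - 2b^2$.
Hence $\nu_1 + \nu_2 \le 2b + 2 \sqrt{2 - b - b^2} \le 10/3$, which proves the claim.

Now \eqref{eq:count} gives $\sum_{i \ge 2} p_i \le 36 (\varepsilon - 1)$.
For a general hyperplane section $S_0$ through $\msp$, the pair $(S_0, M|_{S_0})$ is log canonical by (A).
Hence so is $(V, S_0 + M)$ near $\msp$, which gives $p_1 \le \varepsilon$.
Therefore $a (E) + 1 \le 2 \sum p_i + 1 \le 74 \varepsilon$.
\end{proof}

\section{Birational superrigidity of hypersurface fibrations}

For a hypersurface fibration with local equation $f (x_0,\dots,x_N) = 0$, we denote by $\mfj$ the ideal sheaf on the total space generated by the $\partial f/\partial x_j$.
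It is a Fitting ideal of the sheaf of relative differentials, and it commutes with base change.

\subsection{Two local estimates}

Let $X/B$ be nonsingular.
A divisor $E$ over $X$ is {\it vertical} if its center does not dominate $B$, and {\it horizontal} otherwise.
If $E$ is vertical, then $v_E|_{\mbC (B)} = c \cdot v_P$ for an integer $c \ge 1$ and a prime divisor $P$ on a nonsingular projective model $B' \to B$.
We set
\[
\alpha (E) := c \, (a (P) + 1),
\]
where $a (P)$ is the discrepancy of $P$ over $B$.

\begin{Lem} \label{lem:jac}
We have $v_E (\mfj) \le \alpha (E) - 1$.
Moreover, if $\tau$ is a local equation of $P$, then $\tau^{a (P) + 1}$ is integral over $\mfj$ on $X \times_B B'$, over some neighborhood of the generic point of $P$.
\end{Lem}

\begin{proof}
Let $\eta$ be a local generator of $\Omega_B^k$, where $k = \dim B$.
Since $X$ is nonsingular, $\mfj$ is also generated by the maximal minors of $\pi^* \Omega_B \to \Omega_X$.
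Thus $\pi^* \eta \in \mfj \cdot \Omega_X^k$.
At a general point of $E$, the map to $B'$ has the form
\begin{equation} \label{eq:coord}
(u, y, b) \mapsto (\tau, b) = (u^c, b)
\end{equation}
in analytic coordinates, where $E = (u = 0)$, $y = (y_1,\dots,y_{N-1})$ and $b = (b_1,\dots,b_{k-1})$.
There $\eta$ pulls back to a unit times $u^{\alpha (E) - 1} d u \wedge d b$.
This proves the first assertion.

Consider the divisor defined by $\mfj$ on the normalized blowup of $\mfj$ on $X \times_B B'$.
After shrinking $B'$ around the generic point of $P$, each of its components dominates $P$.
The first assertion, applied to these components, shows that $\tau^{a (P) + 1}$ vanishes on this divisor.
This is the second assertion.
\end{proof}

Next let $\mcX \to C$ be a hypersurface fibration over a curve with nonsingular general fiber.
The variety $\mcX$ is Gorenstein, but it need not be normal.
Let $\psi \colon Y \to \mcX$ be a resolution, $o \in C$ a point with local parameter $s$, and $G$ a component of multiplicity $1$ of the fiber of $Y$ over $o$.
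Put $\nu = \ord_G$ and let $\rho$ be the coefficient of $G$ in $K_{Y/C} - \psi^* K_{\mcX/C}$.

\begin{Lem} \label{lem:linear}
Let $e \ge 0$ be an integer such that, for every basis $x_0,\dots,x_N$ of the linear forms over $\mcO_{C,o}$, the form $f|_{x_N = 0}$ is not divisible by $s^{e+1}$.
Then every such basis satisfies
\[
\sum_{j=0}^N \nu (x_j) \le (N+1)(\rho + \nu (\mfj)) + e.
\]
\end{Lem}

\begin{proof}
Order the basis so that $0 = \nu (x_0) \le \cdots \le \nu (x_N)$.
Adding general constant multiples of $x_N$ to the other $x_j$ does not change these numbers, and afterwards $\nu (\partial f/\partial x_N) = \nu (\mfj)$.
We work in the chart $x_0 = 1$.
There $\omega_{\mcX/C}$ is generated by $d x_1 \wedge \cdots \wedge d x_{N-1}/(\partial f/\partial x_N)$.
Hence $d s \wedge d x_1 \wedge \cdots \wedge d x_{N-1}$ vanishes along $G$ to order $\rho' := \rho + \nu (\mfj)$.

The map $Y \ratmap C \times \mbA^{N-1}$ given by $x_1,\dots,x_{N-1}$ is generically finite and is defined at the generic point of $G$.
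Let $D$ be an effective $\mbQ$-divisor on $C \times \mbA^{N-1}$ whose restriction to $(s = 0)$ is defined and log canonical.
By inversion of adjunction, $(s = 0) + D$ is log canonical near $(s = 0)$.
Log canonicity is preserved by crepant pullback under generically finite maps \cite[Proposition 5.20]{KM}.
Since $\nu (s) = 1$, this gives $\nu (D) \le \rho'$.

Taking $D = (x_1 \cdots x_{N-1} = 0)$, we get $\nu (x_1) + \cdots + \nu (x_{N-1}) \le \rho'$.
Now write $f = x_N f_1 + s^{e'} h$, where $e' \le e$ and $h$ is a form of degree $N$ in $x_0,\dots,x_{N-1}$ not divisible by $s$.
The divisor $D = \frac{1}{N} (h = 0)$ restricts to a divisor of multiplicity at most $1$ at every point of $(s = 0)$.
Hence $\nu (x_N) \le \nu (x_N f_1) = e' + \nu (h) \le e + N \rho'$.
Adding the two estimates proves the lemma.
\end{proof}

\subsection{The global inequality}

\begin{Prop} \label{prop:key}
Let $X/B$ be a nonsingular hypersurface fibration of degree $N$.
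Let $\mcH \subset |-n K_X + \pi^* Q|$ be movable, with $n > 0$, and let $W$ be a resolution of $\mcH$.
Then
\[
K_W + \frac{1}{n} \mcH_W - \left( K_B + \frac{1}{c_N} \Lambda \right)
\]
is nonnegative on general curves.
\end{Prop}

\begin{proof}
Put $M = \frac{1}{n} \mcH$, $M_W = \frac{1}{n} \mcH_W$ and $A = \frac{1}{n} Q$.
Then
\begin{equation} \label{eq:KW}
K_W + M_W \sim_{\mbQ} A + \sum_E (a (E) - v_E (M)) E,
\end{equation}
where $E$ runs over the exceptional divisors of $W \to X$.
The horizontal ones have nonnegative coefficient by Theorem \ref{thm:dF}.

{\it Step 1: choice of $W^{\circ}$ and $\Sigma$.}
Choose $B' \to B$ on which the divisors $P$ attached to all the vertical $E$ appear.
Let $B^{\circ} \subset B$ be a dense open set over which $B' \to B$ is an isomorphism, $X$ and $W$ are smooth, and no vertical $E$ lies.
We also require that $W_b \to X_b$ is birational and $\mcH|_{X_b}$ is movable for $b \in B^{\circ}$.
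Let $W^{\circ}$ be the preimage of $B^{\circ}$ with the exceptional divisors removed.

Since $\pi$ is flat, every divisor in the preimage in $W$ of the set $Z_B$ of Remark \ref{rem:fibers} is one of the vertical $E$.
Let $\Sigma$ consist of the remaining components of this preimage and of a proper closed subset of each vertical $E$.
We choose these subsets so that the following hold at each point of $E \setminus \Sigma$:
\begin{itemize}
\item No other exceptional divisor passes through the point, and $\mfj \cdot \mcO_W = \mcO_W (- v_E (\mfj) E)$ near it.
\item $W \ratmap B'$ is a morphism of the form \eqref{eq:coord}, and $K_{B'/B} = a (P) P$ near the image point.
\item The image in $B'$ lies in the neighborhood given by Lemma \ref{lem:jac}.
\item If $\alpha (E) = 1$, so that $P$ is a divisor on $B$, then the image in $B$ is not in $Z_B$.
\end{itemize}

Let $\Gamma$ meet $W^{\circ}$ and miss $\Sigma$.
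If $\Gamma$ maps to a point of $B$, then it meets no vertical $E$, and the assertion follows from \eqref{eq:KW}.
We assume that it does not.

{\it Step 2: base change.}
Suppose that $r$ points of the normalization of $\Gamma$ lie on vertical exceptional divisors.
Let $C$ be a nonsingular irreducible cover of the normalization, of degree $l$, which is totally ramified at these points.
Such a cover exists for every $l \ge 1$.
We call the corresponding $r$ points of $C$ {\it special}.

Put $\mcX = X \times_B C$, and let $\psi \colon Y \to \mcX$ be a sufficiently high log resolution, with induced fibration $g \colon Y \to C$.
Write
\[
K_{Y/C} = \psi^* K_{\mcX/C} + R,
\]
and write the pullback of $M$ to $Y$ as $M_Y + \Phi$, where $M_Y$ is free and $\Phi$ is the fixed part.
We may assume that the supports of $R$ and $\Phi$ together form a simple normal crossing divisor.

For each $o \in C$ we choose a component $G_o$ of multiplicity $1$ of $g^* (o)$.
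We denote its valuation by $\nu_o$ and its coefficient in $R$ by $\rho_o$.
Let $S_o$ be the supremum of $\frac{1}{N+1} \sum_j \nu_o (x_j)$ over the bases of the linear forms over $\mcO_{C,o}$.
If $o$ is not special, then $\mcX_o$ is integral and we let $G_o$ be its proper transform.
In this case $\rho_o = S_o = 0$.

Let $o$ be special, lying on $E$.
Put $a = a (E)$ and $\alpha = \alpha (E)$, and let $i$ be the multiplicity at $o$ of the pullback of $E$ to $C$.
In the coordinates \eqref{eq:coord}, the curve is given by $s \mapsto (u (s), y (s), b (s))$ with $\ord_s u (s) = i$.
The map
\[
(s, y) \mapsto (u (s), y, b (s))
\]
parametrizes a smooth branch of $W \times_{B'} C$.
This fiber product is birational to $\mcX$ over the generic point of $C$.
So $(s = 0)$ defines a prime divisor $G_o$ over $\mcX$ of multiplicity $1$, and we may assume that it appears on $Y$.

Generators of $\omega_X$ and $\omega_B$ pull back to units times $u^a d u \wedge d y \wedge d b$ and $u^{\alpha - 1} d u \wedge d b$.
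Hence a generator of $\omega_{X/B}$ restricts to a unit times $u^{a + 1 - \alpha} d y$ on the nearby fibers.
Together with Lemma \ref{lem:jac}, this gives
\begin{equation} \label{eq:special}
\rho_o = i (a + 1 - \alpha), \qquad \nu_o (\mfj) \le i (\alpha - 1), \qquad \nu_o (\Phi) \ge i \, v_E (M).
\end{equation}

{\it Step 3: at a special point we have}
\begin{equation} \label{eq:S}
S_o \le i (a + \alpha - 1).
\end{equation}
In any basis of the linear forms over $\mcO_{C,o}$, write the equation of $\mcX$ as $f = x_N f_1 + f_2$, where $f_2$ does not involve $x_N$.
Suppose that $s^e$ divides $f_2$.
The equations $x_N = f_1 = f_2 = 0$ have a solution in $\mbP^N$ over a finite extension of $\mbC [[s]]$.
This is an arc on $\mcX$ along which every $\partial f/\partial x_j$ is divisible by $s^e$.
The function $\tau^{a (P) + 1}$ is integral over $\mfj$ and has order $i \alpha$ in $s$, so $e \le i \alpha$.
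If $\alpha = 1$, then $\mcX_o$ is integral and $e = 0$.
In either case $e/(N+1) \le i (\alpha - 1)$.
Since $\rho_o + \nu_o (\mfj) \le i a$ by \eqref{eq:special}, Lemma \ref{lem:linear} gives \eqref{eq:S}.

{\it Step 4: a sheaf of linear forms.}
Fix a rational number $q > c_N - 1$, and note that $q > 1$.
Put $\gamma = 1 + 1/q$ and $\Theta = R - \gamma \Phi$.
Write $\Theta = \Theta^{\mathrm{v}} + \Theta^+ - \Theta^-$, where $\Theta^{\mathrm{v}}$ is vertical over $C$ and $\Theta^{\pm}$ are effective, horizontal and without common components.
By Proposition \ref{prop:lct}, the pair $(X_b, \gamma M|_{X_b})$ is klt for $b \in B^{\circ}$.
Hence the coefficients of $\Theta^-$ are less than $1$.

Let $J$ be the pullback of $(q+1)(A - K_B)$ to $C$.
Since $M \sim_{\mbQ} - K_{X/B} + A - K_B$, we have
\[
q (K_{Y/C} + \gamma M_Y) \sim_{\mbQ} - \psi^* K_{\mcX/C} + g^* J + q \Theta.
\]
Choose an integral divisor $J_1$ on $C$ with $\deg J < \deg J_1 \le \deg J + 1$, and put
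\[
L = - \psi^* K_{\mcX/C} + g^* J_1 + \lceil q (\Theta^{\mathrm{v}} + \Theta^+) \rceil.
\]
Then $\frac{1}{q} L - K_{Y/C}$ is $\mbQ$-linearly equivalent to the sum of the semiample divisor $\gamma M_Y + \frac{1}{q} g^* (J_1 - J)$ and of
\[
\Theta^- + \tfrac{1}{q} \{ - q (\Theta^{\mathrm{v}} + \Theta^+) \}.
\]
The latter has simple normal crossing support and coefficients in $[0,1)$.
By Lemma \ref{lem:semipos}, the sheaf $\mcW = g_* \mcO_Y (L)$ satisfies $\mu (\mcW) \ge -q$.

We now bound $\mu (\mcW)$ from above.
Since $\Theta^+$ is exceptional on the generic fiber, $\mcW (-J_1)$ and the pullback $\mcU_C$ of $\mcU$ have the same generic stalk, of dimension $N+1$.
For $o \in C$, choose a basis $x_0,\dots,x_N$ of $\mcU_{C,o}$ and integers $d_j$ such that the $s^{d_j} x_j$ form a basis of $\mcW (-J_1)_o$.
Looking at the order along $G_o$, we find
\[
- d_j \le \nu_o (x_j) + \lceil q \rho_o - (q+1) \nu_o (\Phi) \rceil.
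\]
As $\mu (\mcU_C) = - (\Lambda \cdot C)$, it follows that
\[
\mu (\mcW) \le \deg J_1 - (\Lambda \cdot C) + \sum_{o \in C} \left( S_o + \lceil q \rho_o - (q+1) \nu_o (\Phi) \rceil \right).
\]
The terms at non-special points are nonpositive.
By \eqref{eq:special}, \eqref{eq:S} and $q > 1$, the term at a special point is at most
\begin{multline*}
i (a + \alpha - 1) + q i (a + 1 - \alpha) - (q+1) i \, v_E (M) + 1 \\
\le (q+1) \, i \, (a - v_E (M)) + 1.
\end{multline*}
We add these up and compare with \eqref{eq:KW}, where the horizontal terms are nonnegative on $\Gamma$.
This gives
\[
-q \le \mu (\mcW) \le l \, \big( ((q+1)(K_W + M_W - K_B) - \Lambda) \cdot \Gamma \big) + r + 1.
\]
Neither $q$ nor $r$ depends on $l$.
Letting $l \to \infty$ and then $q \to c_N - 1$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
By Proposition \ref{prop:key}, we can apply Proposition \ref{prop:NF} with $P = K_B + \frac{1}{c_N} \Lambda$.
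\end{proof}

\section{Non-rigid hypersurface fibrations in scrolls}

\subsection{Scrolls over $\mbP^k$}

For integers $d_0,\dots,d_N$, let $P_k (d_0,\dots,d_N)$ be the $\mbP^N$-bundle over $\mbP^k$ with Cox ring $\mbC [t_0,\dots,t_k,x_0,\dots,x_N]$, where $t_i$ has class $F$ and $x_j$ has class $H + d_j F$.
For a hypersurface fibration $X \in |N H + e F|$, adjunction gives
\begin{equation} \label{eq:scroll}
-K_X = H + \Big( k + 1 - e + \sum d_j \Big) F, \qquad
\Lambda = \Big( e - \frac{N}{N+1} \sum d_j \Big) F.
\end{equation}

\begin{Example} \label{ex:sharp}
Let $X$ be a general member of the free linear system $|N H|$ on $P_k (0,\dots,0,-k,-k)$.
It is a nonsingular hypersurface fibration with $\Lambda = \frac{2 N k}{N+1} F$.
A general member $D$ of the pencil spanned by $x_{N-1}$ and $x_N$ is nonsingular with $K_D = - F|_D$.
So $D$ is uniruled by the Miyaoka--Mori criterion, and the pencil does not factor through $\pi$.
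For any $c < 2N/(N+1)$, the divisor $c K_{\mbP^k} + \Lambda$ is ample when $k \gg 0$.
Thus $c_N$ cannot be replaced by $c$ in Theorem \ref{mainthm}.
\end{Example}

\subsection{Rational fibrations satisfying the $K$-condition}

The examples are obtained from a divisor of bi-degree $(1,N)$ in $\mbP^1 \times \mbP^N$ by fiberwise transformations at Eckardt points.
Transformations of this type were used by Corti \cite{Cor} and Koll\'ar \cite{Kol97} in the study of models of cubic surfaces and other hypersurfaces.

\begin{proof}[Proof of Theorem \ref{mainthm2}]
Let $r \ge 1$ be an integer and put $d = (N-1) r - 1$.
Choose linear forms $\ell_1, \ell_3, \ell_4, \dots, \ell_N$ in $t_0, t_1$ such that no two among these forms, $t_0$ and $t_1$ are proportional.
Let $X \in |N H + F|$ be the hypersurface in $P_1 (r,-d,r,-d,0,\dots,0)$ defined by
\[
f = x_0^{N-1} x_1 + \ell_1 t_0^{N d} x_1^N + x_2^{N-1} x_3 + \ell_3 t_1^{N d} x_3^N + \sum_{i=4}^N \ell_i x_i^N.
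\]

We prove (1).
A fiber is singular only if the coefficient of one of the displayed monomials $x_i^N$ vanishes on it.
Its only singular point is then the $x_i$-coordinate point.
Hence all fibers are normal and irreducible, and $\rho (X) = 2$.
Over the zeros of the $\ell_i$, the coefficient vanishes simply and $X$ is nonsingular.
So $X$ has just two singular points, which lie over $t_0 = 0$ and $t_1 = 0$.
They are isolated hypersurface singularities of dimension $N \ge 4$, so they are factorial by Grothendieck's theorem.

At either point, the fiber $F_0$ has equation $z_0^{N-1} + G (z_1,\dots,z_{N-1}) = 0$, where $G$ is a nonsingular form of degree $N$.
This is an isolated weighted homogeneous singularity whose weights have sum $\frac{1}{N-1} + \frac{N-1}{N} > 1$.
It is therefore canonical \cite[\S 4]{Reid}.
By inversion of adjunction, $(X, F_0)$ is plt near $F_0$.
As $K_X + F_0$ is Cartier, every divisor $E$ centered at the singular point has $a (E) \ge v_E (F_0) \ge 1$.
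Thus $X$ is terminal.

We prove (2).
The affine hypersurface $(f = 0) \subset \mbA^{N+3}$ is Cohen--Macaulay.
Since $f \notin (t_0, t_1)$, it meets the irrelevant locus in codimension at least $2$.
Hence every section of $\mcO_X (n H + m F)$ is given by a polynomial.
All the $d_j$ are at least $-d$, so a non-zero section exists only if $m \ge - n d$.
By \eqref{eq:scroll} we have $-K_X = H + (1 + 2r - 2d) F$.
It follows that $-K_X + j F$ is not pseudo-effective for
\[
j < d - 2r - 1 = (N-3) r - 2.
\]
Moreover $\deg \Lambda = 1 + \frac{2N}{N+1} ((N-2) r - 1)$.
So (2) holds for large $r$.

We prove (3).
Substitute
\[
x_0 = t_0^r y_0, \quad x_1 = t_0^{-d} y_1, \quad x_2 = t_1^r y_2, \quad x_3 = t_1^{-d} y_3, \quad x_i = y_i \ (i \ge 4).
\]
This maps $X$ birationally onto the irreducible divisor
\[
t_0 y_0^{N-1} y_1 + \ell_1 y_1^N + t_1 y_2^{N-1} y_3 + \ell_3 y_3^N + \sum_{i=4}^N \ell_i y_i^N = 0
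\]
in $\mbP^1 \times \mbP^N$.
The equation is linear in $t_0, t_1$, so the projection to $\mbP^N$ is birational.
\end{proof}

\subsection{Nonsingular fibrations satisfying the movable $K$-condition}

\begin{proof}[Proof of Theorem \ref{mainthm3}]
Put
\[
a = \sum_{i=0}^{N-3} t_i^{N (N-1)}, \qquad G = x_1^{N-1} x_2 + x_2^N + \cdots + x_{N-1}^N,
\]
and let $X \in |N H|$ be the hypersurface in $P_{N-3} (1,0,\dots,0,1-N)$ defined by
\[
x_0^{N-1} x_N + a x_N^N + G = 0.
\]
The fibers over $(a \ne 0)$ are nonsingular, and the others are singular only at the $x_N$-coordinate point.
Since $(a = 0)$ is nonsingular, so is $X$.
Thus $X/\mbP^{N-3}$ is a Fano--Mori fiber space, and $-K_X = H$ by \eqref{eq:scroll}.

Consider the prime divisor $D = (x_N = G = 0)$ on $X$.
Over a line in $\mbP^{N-3}$, take $(x_1,\dots,x_{N-1})$ to be a constant non-zero solution of $G = 0$, take $x_0$ to be a linear form in the $t_i$, and put $x_N = 0$.
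This defines a curve $\Gamma \subset D$ with $(H \cdot \Gamma) = 0$ and $(F \cdot \Gamma) = 1$.
Such curves cover a dense subset of $D$.
Hence any movable $\mcH \subset |-n K_X + m F|$ has $m = (\mcH \cdot \Gamma) \ge 0$, which is the movable $K$-condition.

The rational function $\varphi = x_2/(t_0^{N-1} x_N)$ is not constant on the fibers of $\pi$.
In the chart $t_0 = x_N = 1$, its fiber over $\lambda$ is the chart $t_0 = 1$ of the hypersurface
\[
x_0^{N-1} + \lambda x_1^{N-1} + \sum_{i=3}^{N-1} x_i^N + (1 + \lambda^N) t_0^{N (N-1)} + \sum_{i=1}^{N-3} t_i^{N (N-1)} = 0
\]
in the weighted projective space where $x_0, x_1$ have weight $N$, the other $x_i$ have weight $N-1$, and the $t_i$ have weight $1$.
For general $\lambda$ this hypersurface is quasi-smooth.
It is well formed, because the common zero locus of the $t_i$ has codimension $N - 2 \ge 2$ in it.
Its degree is $N (N-1)$ and the weights have sum $N (N-1) + 1$.
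It is therefore a Fano variety with quotient singularities, and so it is rationally connected \cite{Zha}.
Thus $\varphi$ gives the required pencil.
\end{proof}

\end{document}
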